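\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
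\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[The maximal Hilbert transform and general measures]{Two weight testing conditions and general measures: The maximal Hilbert transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two weight $L^p$ inequality for the maximal truncations of the Hilbert transform was characterized by Lacey, Sawyer and Uriarte-Tuero when the measure on the domain side is doubling. We characterize it for two arbitrary locally finite measures and every $1<p<\infty$. Two testing conditions suffice, and no Poisson or energy condition is assumed. For $p \ge 2$ the forward condition involves only indicators of intervals, and for $p=2$ the answer consists of the $A_2$ condition and two interval tests. The proof groups the martingale differences of the function under study into blocks, using the stopping data of that same function.
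\end{abstract}

\maketitle

\section{Introduction}
Let $\sigma$ and $\omega$ be locally finite Borel measures on $\R$. Let $1<p<\infty$ and $q = p/(p-1)$. For a compactly supported $f \in L^1(\sigma)$ and $\eps>0$ put
\[
H_\eps f(x) = \int_{|x-y|>\eps} \frac{f(y)}{x-y}\,d\sigma(y), \qquad Mf(x) = \sup_{r>0} \frac1r \int_{|x-y|\le r} |f|\,d\sigma .
\]
The subject of this paper is the maximal Hilbert transform
\[
\cH f = \sup_{\eps>0} |H_\eps f| + Mf .
\]
The second term accounts for truncations that are slightly off centre. Indeed, if $f \ge 0$ and $x$ is not an atom of $\sigma$, then $\cH f(x)$ is comparable to
\[
\sup_{1/4 \le \eps_1/\eps_2 \le 4} \Big| \int_{\R \setminus [x-\eps_1,x+\eps_2]} \frac{f(y)}{x-y}\,d\sigma(y) \Big| ,
\]
which is the kind of maximal truncation considered in \cite{LSU}. For $f \ge 0$ it is also comparable to the non-tangential maximal function of the Cauchy integral of $f\,d\sigma$, see Lemma \ref{lem:N}.

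The two weight problem asks for which pairs $(\sigma,\omega)$ one has
\begin{equation}\label{eq:main}
\|\cH f\|_{L^p(\omega)} \le \cN \|f\|_{L^p(\sigma)}
\end{equation}
for all compactly supported $f \in L^p(\sigma)$. We answer this with no restriction on the measures or on the exponent.

\begin{thm}\label{thm:main}
The inequality \eqref{eq:main} holds if and only if there are finite constants $\cT$ and $\cT_*$ such that the following is true for every bounded interval $I$:
\begin{enumerate}
\item
\[
\int_I (\cH 1_E)^p\,d\omega \le \cT^p \sigma(I),
\]
where $E = I$ if $p \ge 2$, and $E$ runs over the Borel subsets of $I$ if $p<2$;
\item
\[
\int_I \cH(f1_I)\,d\omega \le \cT_* \|f\|_{L^p(\sigma)}\, \omega(I)^{1/q}, \qquad f \in L^p(\sigma).
\]
\end{enumerate}
Condition \textup{(2)} may be replaced by the following condition on the linear operator:
\[
\cT_w := \sup_{\eps>0} \|H_\eps\|_{L^p(\sigma) \to L^{p,\infty}(\omega)} < \infty .
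\]
The best constants satisfy $\cN \sim \cT + \cT_* \sim \cT + \cT_w$, with implied constants depending only on $p$.
\end{thm}

When $p=2$ all the conditions can be stated in terms of intervals. Write $H^\omega_\eps$ for the truncated Hilbert transform with $\omega$ in place of $\sigma$, and
\[
P(\sigma,I) = \int_\R \frac{|I|}{(|I|+\dist(y,I))^2}\,d\sigma(y).
\]

\begin{cor}\label{cor:L2}
For $p=2$ the inequality \eqref{eq:main} holds if and only if, uniformly over bounded intervals $I$ and $\eps>0$,
\[
P(\sigma,I)P(\omega,I) \lesssim 1, \quad \int_I (\cH 1_I)^2\,d\omega \lesssim \sigma(I), \quad \int_I |H^\omega_\eps 1_I|^2\,d\sigma \lesssim \omega(I).
\]
\end{cor}

We now place these results among the earlier ones. Testing conditions for two weight inequalities go back to Sawyer's theorems on the maximal function \cite{S1} and on fractional and Poisson integrals \cite{S2}. For the linear Hilbert transform on $L^2$, the characterization conjectured by Nazarov, Treil and Volberg (see \cite{NTV}) was proved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}. Hyt\"onen \cite{Hy} extended it to measures with common point masses. Later work on linear operators includes the $L^2$ theorems for the Cauchy transform from the line to the half-plane \cite{LSSUW} and for Riesz transforms with one measure on a curve \cite{LSSW}.

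The closest predecessor of Theorem \ref{thm:main} is due to Lacey, Sawyer and Uriarte-Tuero \cite{LSU}. They characterize the weak type inequality for maximal singular integrals with general measures. For the strong type inequality they assume that $\sigma$ is doubling. Their conditions are then an $A_p$ condition with tails, condition (1) for all subsets $E$, condition (2), and for $p>2$ an additional Poisson condition. For dyadic model operators, testing theorems for maximal truncations were obtained in \cite{HLMORSU}. As far as we know, the doubling assumption had not been removed for the Hilbert transform itself, even for $p=2$. Theorem \ref{thm:main} removes it, and it also removes the $A_p$ and Poisson conditions from the hypotheses. For $p \ge 2$ it replaces arbitrary sets by intervals.

Let us describe the proof. We start with the level set argument of \cite{S2,LSU}. It reduces matters to estimating the operator on $f1_Q$ for a family of Whitney intervals $Q$. We then expand $f1_Q$ in martingale differences with respect to $\sigma$. To use condition (2) we need the pieces of $f$ to be $\ell^p$-summable in $L^p(\sigma)$, and to use condition (1) we need them to be bounded. Without doubling, the usual Calder\'on--Zygmund decomposition does not give bounded pieces. For $p<2$, a decomposition chosen in advance does not give $\ell^p$-summable ones.

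Here we use the idea of Lacey and Martikainen \cite{LM}, from their non-homogeneous local $Tb$ theorem. They build the Calder\'on--Zygmund stopping data of a fixed function into the martingale operators, and they prove the square function estimate for that function only. Our version of this estimate is Proposition \ref{prop:SF}. The large jumps caused by the lack of doubling are split off as in the decomposition of Davis \cite{D}.

The pieces of $f$ that lie deep inside the level sets are controlled by an $L^q$ relative of the functional energy inequality of \cite{LSSU}, Proposition \ref{prop:Poisson}. As in \cite{NTV,LSUe,LSSU}, the energy estimate behind it comes from the monotonicity of the kernel. We prove the inequality directly, by an absorption argument that works for every $p$.

We close with two remarks on scope. If $M$ maps $L^p(\sigma)$ to $L^p(\omega)$, then Theorem \ref{thm:main} characterizes the boundedness of the symmetric truncations $\sup_\eps|H_\eps f|$. We do not treat that operator when $M$ is unbounded. Nor do we claim that intervals suffice in (1) when $p<2$.

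\subsection{Notation}
Implied constants depend only on $p$. Dyadic intervals are of the form $[a,b)$. We write:
\begin{itemize}
\item $\|f\|_s = \|f\|_{L^s(\sigma)}$ and $\av{f}_I = \sigma(I)^{-1}\int_I f\,d\sigma$;
\item $I_-$, $I_+$ for the left and right halves of $I$, called its children;
\item $I^{(s)}$ for the dyadic interval containing $I$ with $|I^{(s)}| = 2^s|I|$;
\item $I^{\mathrm{mid}} = \{x \in I\colon \dist(x,\partial I) \ge |I|/6\}$;
\item $M_d$ for the dyadic maximal operator with respect to $\sigma$;
\item $\iota$ for the function $\iota(y) = y$.
\end{itemize}

\section{Martingale blocks $\Pi_{\cB}$}\label{sec:blocks}
In this section we fix a dyadic grid $\cD$, an interval $Q^* \in \cD$ with $\sigma(Q^*)>0$, and a bounded Borel function $f \ge 0$. We only consider dyadic intervals that are contained in $Q^*$ and have positive $\sigma$-measure. Let
\[
\Delta_I \varphi = \sum_{I' \in \{I_-,I_+\}} (\av{\varphi}_{I'} - \av{\varphi}_I)1_{I'},
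\]
where a child of measure zero is omitted. We use two theorems of Burkholder \cite{B}. For $1<s<\infty$, $t>0$ and any collection $\cA$ of dyadic subintervals of $R \in \cD$,
\begin{gather}
\Big\|\sum_{I \in \cA} \Delta_I \varphi\Big\|_s \sim_s \Big\|\Big(\sum_{I \in \cA} |\Delta_I \varphi|^2\Big)^{1/2}\Big\|_s \lesssim_s \|\varphi 1_R\|_s, \label{eq:B1}\\
\sigma\Big(\Big\{\sup_n \Big|\sum_{I \in \cA,\ |I|>2^n} \Delta_I \varphi\Big| > t\Big\}\Big) \lesssim t^{-1}\|\varphi 1_R\|_1. \label{eq:B2}
\end{gather}
The series in \eqref{eq:B1} converges unconditionally in $L^s(\sigma)$.

We construct a stopping family $\cF$, starting from $Q^* \in \cF$. Suppose that $F \in \cF$. Call $J \subset F$ an \emph{$F$-jump} if $\av{f}_{J'} > 4\av{f}_F$ for some child $J'$ of $J$. For $I \subset F$, let $m_F(I)$ be the constant value on $I$ of $\sum_J \Delta_J f$, where $J$ runs over the intervals with $I \subsetneq J \subset F$ that are not $F$-jumps. The stopping children of $F$ are the maximal intervals $I \subsetneq F$ for which
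\[
\av{f}_I > 4\av{f}_F \qquad \text{or} \qquad |m_F(I)| > K\av{f}_F .
\]
Here $K$ is a large absolute constant. We add these intervals to $\cF$ and iterate. The corona $\cC_F$ consists of the intervals $I \subset F$ that are not contained in a stopping child of $F$. For $Q \subset Q^*$ let $Q^a$ be the minimal member of $\cF$ containing $Q$. Thus $Q \in \cC_{Q^a}$, and
\begin{equation}\label{eq:corona}
\av{f}_I \le 4\av{f}_F, \qquad |m_F(I)| \le K\av{f}_F, \qquad I \in \cC_F .
\end{equation}

\begin{lem}\label{lem:data}
The stopping data satisfy
\[
\sum_{F \in \cF} \av{f}_F^p\,\sigma(F) \lesssim \|f1_{Q^*}\|_p^p .
\]
\end{lem}
\begin{proof}
The stopping children of $F$ of the first kind have total measure at most $\sigma(F)/4$. By \eqref{eq:B2} the same holds for those of the second kind, provided that $K$ is large. So the part of $F$ outside its stopping children has measure at least $\sigma(F)/2$. These parts are pairwise disjoint, and $M_d(f1_{Q^*}) \ge \av{f}_F$ on $F$. The claim follows from the $L^p(\sigma)$ boundedness of $M_d$.
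\end{proof}

\begin{defn}
We partition the dyadic subintervals of $Q^*$ into \emph{blocks} $\cB$. Each block has a \emph{top} $T(\cB)$, a dyadic interval containing all of its members.
\begin{itemize}
\item If $p \ge 2$, every interval $I$ forms a block by itself, with top $I$.
\item Let $p<2$ and $F \in \cF$. The intervals of $\cC_F$ that are not $F$-jumps form a block $\cB_F$ with top $F$. Every $F$-jump $J \in \cC_F$ forms a block by itself, with top $J$.
\end{itemize}
We write
\[
\Pi_{\cB}\varphi = \sum_{I \in \cB} \Delta_I \varphi, \qquad S_{\cB}\varphi = \Big(\sum_{I \in \cB} |\Delta_I \varphi|^2\Big)^{1/2} .
\]
\end{defn}

\begin{lem}\label{lem:bounded}
If $p<2$ and $F \in \cF$, then $|\Pi_{\cB_F} f| \le (K+4)\av{f}_F 1_F$ holds $\sigma$-a.e.
\end{lem}
\begin{proof}
Order the series by decreasing side length. At almost every point of $F$, each partial sum equals $m_F(I)$, where $I$ is either in $\cC_F$ or a stopping child of $F$. In the first case use \eqref{eq:corona}. In the second case the parent $J$ of $I$ belongs to $\cC_F$. If $J$ is an $F$-jump, then $m_F(I) = m_F(J)$. Otherwise the averages of $f$ over $J$ and its children lie in $[0,4\av{f}_F]$, and so $|m_F(I)-m_F(J)| \le 4\av{f}_F$.
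\end{proof}

\begin{prop}\label{prop:SF}
Let $\cA_1,\cA_2,\ldots$ be pairwise disjoint families of blocks. The function $f$ from which the blocks were built satisfies
\[
\sum_i \Big\|\sum_{\cB \in \cA_i} \Pi_{\cB} f\Big\|_p^p + \sum_{\cB} \|S_{\cB} f\|_p^p \lesssim \|f1_{Q^*}\|_p^p .
\]
\end{prop}
\begin{proof}
By \eqref{eq:B1} the first sum is at most a constant times
\[
\sum_i \int \Big(\sum_{\cB \in \cA_i} (S_{\cB} f)^2\Big)^{p/2} d\sigma .
\]
If $p \ge 2$, this quantity and the second sum are both dominated by the integral of $(\sum_I |\Delta_I f|^2)^{p/2}$, and we apply \eqref{eq:B1} again.

If $p<2$, this quantity is dominated by the second sum. By \eqref{eq:B1} and Lemma \ref{lem:bounded},
\[
\|S_{\cB_F} f\|_p^p \lesssim \av{f}_F^p\,\sigma(F).
\]
Let $J \in \cC_F$ be an $F$-jump, and let $J'$ be a child with $\av{f}_{J'} > 4\av{f}_F \ge \av{f}_J$. Then $J' \in \cF$ and $|\Delta_J f| \le \av{f}_{J'}$. Since $\Delta_J f$ has mean zero,
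\[
\|\Delta_J f\|_1 = 2\int_{J'} \Delta_J f\,d\sigma \le 2\av{f}_{J'}\sigma(J').
\]
Hence $\|\Delta_J f\|_p^p \le 2\av{f}_{J'}^p\,\sigma(J')$. Different jumps give different intervals $J'$, so Lemma \ref{lem:data} completes the proof.
\end{proof}

\begin{rem}
For $p<2$ such an estimate is false for arbitrary blocks, as a sum of Rademacher functions shows. It is essential that the blocks depend on $f$.
\end{rem}

We also need to apply the blocks to the function $\iota$. For dyadic intervals $I$ and $R$ define
\[
\lambda(I) = \sum_{\cB\colon T(\cB) = I} \|S_{\cB}\iota\|_q^q, \qquad e(R) = \int_R |y - \av{\iota}_R|^q\,d\sigma(y).
\]
Both are understood to be zero for intervals of measure zero.

\begin{lem}\label{lem:lambda}
We have $\sum_{I \subset R} \lambda(I) \lesssim e(R)$. In particular, $\lambda(R) \lesssim |R|^q\sigma(R)$.
\end{lem}
\begin{proof}
Put $c = \av{\iota}_R \in R$ and $\varphi = (\iota-c)1_R$. If $p<2$, then $q>2$, and by \eqref{eq:B1}
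\[
\sum_{I \subset R}\lambda(I) \le \int \Big(\sum_{I \subset R} |\Delta_I\varphi|^2\Big)^{q/2} d\sigma \lesssim \|\varphi\|_q^q = e(R).
\]

Let $p \ge 2$, so that $\lambda(I) = \|\Delta_I \varphi\|_q^q$ for $I \subset R$. We may assume that both children of $I$ have positive measure. Let $I'$ be a child of smallest measure. As $\Delta_I\varphi$ has mean zero,
\begin{equation}\label{eq:light}
\lambda(I) \le 2\sigma(I')\,|\av{\varphi}_{I'} - \av{\varphi}_I|^q .
\end{equation}
If $c \notin I$, the right-hand side is at most $2|I|^q$ times the measure of the child farther from $c$. On that child $|I| \le 2|y-c|$. So these intervals contribute at most
\[
2\int_R \sum_{I \ni y,\ |I| \le 2|y-c|} |I|^q\,d\sigma(y) \lesssim e(R).
\]
If $c \in I$, we bound \eqref{eq:light} by $C\sigma(I')\inf_{I'} (M_d\varphi)^q$. The intervals $I'$ that do not contain $c$ are pairwise disjoint. Those that contain $c$ form a nested sequence whose measures at least halve at each step. Hence these terms add up to at most $C\|M_d\varphi\|_q^q \lesssim e(R)$.
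\end{proof}

\section{Beginning of the proof of the testing theorem}
Clearly $\cT + \cT_* + \cT_w \lesssim \cN$. We assume (1) and (2), and we prove that $\cN \lesssim \cT+\cT_*$. The constant $\cT_w$ is dealt with in Section \ref{sec:linear}. By sublinearity and Fatou's lemma it is enough to consider a bounded, compactly supported $f \ge 0$ with $\|f\|_1>0$.

Since $M1_I \ge \sigma(I)/|I|$ on $I$, condition (1) gives the $A_p$ condition
\begin{equation}\label{eq:Ap}
\sigma(I)^{p-1}\omega(I) \le \cT^p|I|^p .
\end{equation}

\subsection{Pointwise estimates}
Let $\Gamma(x) = \{s+it\colon |s-x|<t\}$, and define
\[
C\varphi(z) = \int \frac{\varphi(y)}{z-y}\,d\sigma(y), \qquad N\varphi(x) = \sup_{z \in \Gamma(x)} |C\varphi(z)| .
\]
The function $N\varphi$ is lower semicontinuous. For $z = s+it \in \Gamma(x)$ and $y \in \R$ we have $|z-y| \gtrsim t+|x-y|$.

\begin{lem}\label{lem:N}
We have $N\varphi \lesssim \cH\varphi$. If $\varphi \ge 0$, then also $\cH\varphi \lesssim N\varphi$.
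\end{lem}
\begin{proof}
For $z = s+it \in \Gamma(x)$,
\[
\Big|\frac{1}{z-y} - \frac{1_{\{|x-y|>t\}}}{x-y}\Big| \lesssim \frac{t}{t^2+|x-y|^2} .
\]
Thus $|C\varphi(z) - H_t\varphi(x)| \lesssim M\varphi(x)$. It remains to note that, for $\varphi \ge 0$,
\[
-\operatorname{Im} C\varphi(x+it) \ge \frac{1}{2t}\int_{|x-y| \le t}\varphi\,d\sigma. \qedhere
\]
\end{proof}

\begin{lem}\label{lem:max}
If $x \in Q^{\mathrm{mid}}$ and $|x-x'| \le 10|Q|$, then
\[
\cH(\varphi 1_{Q^c})(x) \lesssim \cH\varphi(x') \qquad \text{and} \qquad \cH(\varphi 1_Q)(x) \lesssim \cH\varphi(x).
\]
\end{lem}
\begin{proof}
Only radii $r \ge |Q|/6$ matter in $M(\varphi 1_{Q^c})(x)$, so this is at most $CM\varphi(x')$. Given $\eps>0$, put $\rho = \max(\eps,20|Q|)$. Then
\[
\Big|\frac{1_{Q^c}(y)1_{\{|x-y|>\eps\}}}{x-y} - \frac{1_{\{|x'-y|>\rho\}}}{x'-y}\Big| \lesssim \frac{\rho}{\rho^2+|x'-y|^2} .
\]
Indeed, both terms are $O(1/\rho)$ when $|x'-y| \le 2\rho$, and all the indicators equal one when $|x'-y|>2\rho$. Therefore $|H_\eps(\varphi 1_{Q^c})(x) - H_\rho\varphi(x')| \lesssim M\varphi(x')$, which gives the first estimate. The second follows from the first with $x'=x$.
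\end{proof}

\subsection{Whitney intervals}
We use the two dyadic grids
\[
\{2^j([0,1)+m+(-1)^j\tau)\colon j,m \in \Z\}, \qquad \tau \in \{0,1/3\}.
\]
At scale $2^j$ the endpoints of one grid are at distance at least $2^j/3$ from those of the other. So, given $x$ and $j$, one of the grids contains an interval $Q$ with $|Q| = 2^j$ and $x \in Q^{\mathrm{mid}}$.

\begin{defn}
A finite family $\cG$ of intervals from one dyadic grid, together with pairwise disjoint Borel sets $E_Q \subset Q^{\mathrm{mid}}$, $Q \in \cG$, is \emph{separated} if
\begin{equation}\label{eq:sep}
\dist(Q',E_Q) \ge 3|Q'| \qquad \text{whenever } Q,Q' \in \cG \text{ and } Q' \subsetneq Q .
\end{equation}
For numbers $g_Q \ge 0$ we write $\|g\| = (\sum_{Q \in \cG} g_Q^q\,\omega(Q))^{1/q}$.
\end{defn}

\begin{prop}\label{prop:key}
For every separated family,
\[
\sum_{Q \in \cG} g_Q \int_{E_Q} N(f1_Q)\,d\omega \lesssim (\cT+\cT_*)\|f\|_p\|g\| .
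\]
\end{prop}

We first show that this proposition implies \eqref{eq:main}. Fix an integer $n$. Let $\Omega_k = \{Nf>2^k\}$ for $k<n$, and let $\Omega_k = \emptyset$ for $k \ge n$. These sets are open. They are also bounded, since $Nf(x) \lesssim \|f\|_1/|x|$ for large $|x|$. Thus
\[
\Sigma := \sum_{k \ge k_0} 2^{kp}\omega(\Omega_k)
\]
is finite for every $k_0$. We claim that $\Sigma \lesssim (\cT+\cT_*)^p\|f\|_p^p$ when $k_0$ is sufficiently negative. Letting $k_0 \to -\infty$ and $n \to \infty$, and using Lemma \ref{lem:N}, we then get \eqref{eq:main}.

For all sufficiently negative $k$, the set $\Omega_k$ and the support of $f$ lie in an interval $I$ with $|I| \sim 2^{-k}\|f\|_1$. By \eqref{eq:Ap} and H\"older's inequality,
\begin{equation}\label{eq:bottom}
2^{kp}\omega(\Omega_k) \lesssim \|f\|_1^p\,\frac{\omega(I)}{|I|^p} \le \cT^p\|f\|_1^p\,\sigma(I)^{1-p} \le \cT^p\|f\|_p^p .
\end{equation}

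Let $\cW_k$ consist of the intervals $Q$ of the two grids with
\[
3|Q| \le \dist(Q,\Omega_k^c) \le 8|Q| .
\]
If $y \in Q \in \cW_k$, then $3|Q| \le \dist(y,\Omega_k^c) \le 9|Q|$. Hence $\sum_{Q \in \cW_k} 1_Q \le 4\cdot 1_{\Omega_k}$. Every $x \in \Omega_k$ belongs to $Q^{\mathrm{mid}}$ for some $Q \in \cW_k$: take $d/8 < |Q| \le d/4$, where $d = \dist(x,\Omega_k^c)$.

Let $Q \in \cW_k$ and $x \in Q^{\mathrm{mid}}$. There is a point $x'$ with $|x-x'| \le 9|Q|$ and $Nf(x') \le 2^k$. Lemmas \ref{lem:N} and \ref{lem:max} give $N(f1_{Q^c})(x) \le (2^a-1)2^k$ for an absolute integer $a \ge 1$. Split $\Omega_{k+a}\setminus\Omega_{k+a+1}$ into disjoint Borel sets $E_{k,Q} \subset Q^{\mathrm{mid}}$, $Q \in \cW_k$. All the sets $E_{k,Q}$ are pairwise disjoint, and
\begin{equation}\label{eq:large}
N(f1_Q) > 2^k \quad \text{on } E_{k,Q}.
\end{equation}
Apply \eqref{eq:bottom} to the first $a$ terms of $\Sigma$, and sum a geometric series in the others. This gives
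\[
\Sigma \lesssim \cT^p\|f\|_p^p + \sum_{k \ge k_0}\sum_{Q \in \cW_k} 2^{kp}\omega(E_{k,Q}).
\]
The pairs $(k,Q)$ with $\omega(E_{k,Q}) \le \beta\omega(Q)$ contribute at most $4\beta\Sigma$ to the double sum. We fix $\beta = \beta(p)>0$ so small that they can be absorbed.

For each $Q$ that occurs in a remaining pair, let $k(Q)$ be the largest corresponding $k$, and put $E_Q = E_{k(Q),Q}$. The remaining pairs containing $Q$ contribute at most
\[
C2^{k(Q)p}\omega(Q) \le C\beta^{-1}2^{k(Q)p}\omega(E_Q).
\]
Divide these intervals into boundedly many classes according to the grid, the parity of $\log_2|Q|$, and the residue of $k(Q)$ modulo $a+1$.

Every finite subfamily $\cG$ of a class is separated. To see this, let $Q' \subsetneq Q$, so that $|Q| \ge 4|Q'|$. If $k(Q') \le k(Q)$, we would have
\[
8|Q'| \ge \dist(Q',\Omega_{k(Q')}^c) \ge \dist(Q,\Omega_{k(Q)}^c) \ge 3|Q| \ge 12|Q'| .
\]
Thus $k(Q') \ge k(Q)+a+1$. It follows that $E_Q \subset \Omega_{k(Q')}^c$, which gives \eqref{eq:sep}.

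Let $\Lambda = \sum_{Q \in \cG} 2^{k(Q)p}\omega(E_Q)$ and $g_Q = 2^{k(Q)(p-1)}$. Then $\|g\|^q \le \Lambda/\beta$. By \eqref{eq:large} and Proposition \ref{prop:key},
\[
\Lambda \lesssim (\cT+\cT_*)\|f\|_p\Lambda^{1/q}.
\]
Therefore $\Lambda \lesssim (\cT+\cT_*)^p\|f\|_p^p$, and the claim about $\Sigma$ follows.

\subsection{Splitting of $f1_Q$}
It remains to prove Proposition \ref{prop:key}. We discard the intervals $Q \in \cG$ with $\sigma(Q)=0$. The maximal members of $\cG$ are disjoint. By H\"older's inequality we may therefore assume that there is only one of them, $Q^*$, and that $f$ vanishes outside $Q^*$. We use the blocks of Section \ref{sec:blocks} built from this $f$ and $Q^*$.

For $Q \in \cG$ let $\ch_{\cG}(Q)$ consist of the maximal members of $\cG$ strictly contained in $Q$. A dyadic interval $I \subset Q$ is \emph{deep in $Q$} if it is contained in a member of $\ch_{\cG}(Q)$. Otherwise it is \emph{near $Q$}. We expand
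\[
f1_Q = \av{f}_Q 1_Q + \sum_{I \subset Q} \Delta_I f = f_Q^{\mathrm{near}} + f_Q^{\mathrm{deep}} + f_Q^{\mathrm{up}} .
\]
Here $f_Q^{\mathrm{near}}$ and $f_Q^{\mathrm{deep}}$ are the sums of $\Pi_{\cB}f$ over the blocks whose top is near $Q$ and deep in $Q$, respectively. The function $f_Q^{\mathrm{up}}$ collects the term $\av{f}_Q1_Q$ and those $\Delta_I f$, $I \subset Q$, for which the block of $I$ has a top strictly containing $Q$. The next three sections treat these parts in turn.

\section{The case $T(\cB)$ is near $Q$}
A dyadic interval is near at most one $Q \in \cG$. Since $f_Q^{\mathrm{near}}$ is supported in $Q$, condition (2) and Proposition \ref{prop:SF} give
\[
\sum_{Q \in \cG} g_Q\int_{E_Q} N f_Q^{\mathrm{near}}\,d\omega \lesssim \cT_*\sum_{Q \in \cG} g_Q\,\omega(Q)^{1/q}\|f_Q^{\mathrm{near}}\|_p \lesssim \cT_*\|f\|_p\|g\| .
\]

\section{The case $T(\cB)$ is deep in $Q$}
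For $I$ deep in $Q$ put
\[
P_Q(I) = \int_{E_Q} \frac{d\omega(x)}{\dist(x,I)^2} .
\]
By \eqref{eq:sep},
\begin{equation}\label{eq:Pconst}
P_Q(I) \sim P_Q(I') \qquad \text{if } I' \text{ is deep in } Q \text{ and } I \subset I' .
\end{equation}

Let $T = T(\cB)$ be deep in $Q$, let $x \in E_Q$ and $z \in \Gamma(x)$. On $T$ the function $\Phi(y) = (z-y)^{-1}$ has Lipschitz constant $L \lesssim \dist(x,T)^{-2}$. For $I \in \cB$ with two children of positive measure,
\[
\int \Phi\,\Delta_I f\,d\sigma = \frac{\sigma(I_-)\sigma(I_+)}{\sigma(I)}\big(\av{f}_{I_+}-\av{f}_{I_-}\big)\big(\av{\Phi}_{I_+}-\av{\Phi}_{I_-}\big).
\]
Because $I_+$ lies to the right of $I_-$, we have $|\av{\Phi}_{I_+}-\av{\Phi}_{I_-}| \le L(\av{\iota}_{I_+}-\av{\iota}_{I_-})$. Using the same identity with $\iota$ in place of $\Phi$, we get
\[
\Big|\int \Phi\,\Delta_I f\,d\sigma\Big| \le L\int |\Delta_I f|\,|\Delta_I\iota|\,d\sigma .
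\]
Sum over $I \in \cB$ to obtain
\[
N(\Pi_{\cB}f)(x) \lesssim \dist(x,T)^{-2}\,\|S_{\cB}f\|_p\|S_{\cB}\iota\|_q .
\]
Now define
\[
V(I) = \sum_{Q\colon I \text{ deep in } Q} g_Q P_Q(I), \qquad D = \Big(\sum_I \lambda(I)V(I)^q\Big)^{1/q} .
\]
By H\"older's inequality and Proposition \ref{prop:SF},
\[
\sum_{Q \in \cG} g_Q\int_{E_Q} N f_Q^{\mathrm{deep}}\,d\omega \lesssim \sum_{\cB}\|S_{\cB}f\|_p\|S_{\cB}\iota\|_q\,V(T(\cB)) \lesssim \|f\|_p\,D .
\]
So the following estimate completes this case.

\begin{prop}\label{prop:Poisson}
We have $D \lesssim (\cT+\cT_*)\|g\|$.
\end{prop}

The proof needs two lemmata. The first handles a single $Q$, and the second controls the interaction of different ones.

\begin{lem}\label{lem:energy}
For every $Q \in \cG$,
\[
\sum_{I \textup{ deep in } Q} \lambda(I)P_Q(I)^q \lesssim \cT_*^q\,\omega(Q).
\]
\end{lem}
\begin{proof}
Let $U$ be the union of the intervals in $\ch_{\cG}(Q)$. It has positive distance to $E_Q$. Define
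\[
h(y) = \int_{E_Q}\frac{d\omega(x)}{x-y}, \qquad y \in U .
\]
If $\varphi \in L^p(\sigma)$ is supported in $U$, then Fubini's theorem and condition (2) give
\[
\Big|\int \varphi h\,d\sigma\Big| \le \int_{E_Q}\cH\varphi\,d\omega \le \cT_*\|\varphi\|_p\,\omega(Q)^{1/q}.
\]
Hence $\|h1_U\|_q^q \le \cT_*^q\,\omega(Q)$.

On $Q' \in \ch_{\cG}(Q)$ we have $h'(y) = \int_{E_Q}(x-y)^{-2}\,d\omega(x) \sim P_Q(Q')$. By Jensen's inequality,
\[
e(Q')P_Q(Q')^q \lesssim \frac{1}{\sigma(Q')}\int_{Q'}\int_{Q'}|h(y)-h(y')|^q\,d\sigma(y)\,d\sigma(y') \lesssim \int_{Q'}|h|^q\,d\sigma .
\]
Sum over $Q'$, and use \eqref{eq:Pconst} and Lemma \ref{lem:lambda}.
\end{proof}

\begin{lem}\label{lem:gain}
Let $j \ge 1$. Let $E$ be a Borel set, and let $\cI$ be a collection of dyadic subintervals of $Q^*$ with $\dist(I,E) \ge 2^j|I|$ for all $I \in \cI$. Then
\[
\Big\|\sum_{I \in \cI}\frac{\lambda(I)}{\dist(\cdot,I)^2}\Big\|_{L^p(E,\omega)} \lesssim \cT\,2^{-j}\Big(\sum_{I \in \cI}\lambda(I)\Big)^{1/p}.
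\]
\end{lem}
\begin{proof}
We may assume that $\cI$ is finite. If $2^{s-1}|I| \le \dist(x,I) < 2^s|I|$, then $x \in 3I^{(s)}$ and $\dist(x,I)^{-2} \le 4|I^{(s)}|^{-2}$. So on $E$ the function in question is at most $4\sum_{s>j}u_s$, where
\[
u_s = \sum_{J \in \cD} t_J 1_{3J}, \qquad t_J = |J|^{-2}\sum_{I \in \cI\colon I^{(s)}=J}\lambda(I).
\]
Fix $s$. It suffices to show that
\begin{equation}\label{eq:us}
\int u_s^p\,d\omega \lesssim \cT^p2^{-sp}\sum_J t_J|J|^2 = \cT^p2^{-sp}\sum_{I \in \cI}\lambda(I).
\end{equation}

By Lemma \ref{lem:lambda} we have $t_J \lesssim 2^{-sq}|J|^{q-2}\sigma(J)$. Note that $q(p-1) = p$ and $(q-2)(p-1) = 2-p$. Together with \eqref{eq:Ap}, this yields
\begin{equation}\label{eq:tJ}
t_J^{p-1}\omega(3J) \lesssim 2^{-sp}|J|^{2-p}\sigma(3J)^{p-1}\omega(3J) \lesssim \cT^p2^{-sp}|J|^2 .
\end{equation}
Let $v_m = \sum_{|J|=2^m}t_J1_{3J}$. The intervals $3J$ in this sum have bounded overlap. If $2^m \le |J|$, at most $C|J|2^{-m}$ of them meet $3J$. Thus \eqref{eq:tJ} gives
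\[
\int_{3J}v_m^{p-1}\,d\omega \lesssim \cT^p2^{-sp}|J|\,2^m .
\]
The right-hand side is geometric in $m$. We sum over $m$, using Minkowski's inequality if $p \ge 2$ and the subadditivity of $t \mapsto t^{p-1}$ if $p<2$, and get
\[
\int_{3J}\Big(\sum_{m\colon 2^m \le |J|}v_m\Big)^{p-1}d\omega \lesssim \cT^p2^{-sp}|J|^2 .
\]
Since $u_s^p \le p\sum_l v_l\big(\sum_{m \le l}v_m\big)^{p-1}$, this proves \eqref{eq:us}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Poisson}]
The function $V$ is bounded because $\cG$ is finite, so $D<\infty$ by Lemma \ref{lem:lambda}. For $Q \in \cG$ put
\[
V_Q^+ = \sum_{R \in \cG\colon R \supsetneq Q} g_R P_R(Q).
\]
Given $I \subset Q^*$, list the members of $\cG$ that contain $I$ as $Q_0(I) \subsetneq Q_1(I) \subsetneq \cdots$. Then $I$ is deep exactly in the intervals $Q_j = Q_j(I)$ with $j \ge 1$. Let $b_j = g_{Q_j}P_{Q_j}(I)$. By \eqref{eq:Pconst} we have
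\begin{equation}\label{eq:Vplus}
V_{Q_j}^+ \sim \sum_{i>j}b_i \le V(I).
\end{equation}
Consequently,
\[
V(I)^q \le q\sum_{j \ge 1}b_j\Big(\sum_{i \ge j}b_i\Big)^{q-1} \lesssim \sum_{j \ge 1}b_j^q + \sum_{j \ge 1}b_j\,(V_{Q_j}^+)^{q-1}.
\]
Multiply by $\lambda(I)$ and sum over $I$. The first term is handled by Lemma \ref{lem:energy}. With $\cI_j(Q) = \{I\colon Q_j(I) = Q\}$ we obtain
\[
D^q \lesssim \cT_*^q\|g\|^q + \sum_{j \ge 1}\sum_{Q \in \cG}g_Q(V_Q^+)^{q-1}\sum_{I \in \cI_j(Q)}\lambda(I)P_Q(I).
\]

If $I \in \cI_j(Q)$, then $|Q_{j-1}(I)| \ge 2^{j-1}|I|$. So \eqref{eq:sep} gives $\dist(I,E_Q) \ge 2^j|I|$. By H\"older's inequality and Lemma \ref{lem:gain},
\[
\sum_{I \in \cI_j(Q)}\lambda(I)P_Q(I) \lesssim \cT\,2^{-j}\omega(Q)^{1/q}\Big(\sum_{I \in \cI_j(Q)}\lambda(I)\Big)^{1/p}.
\]
For fixed $j$ the collections $\cI_j(Q)$, $Q \in \cG$, are disjoint, and $V_Q^+ \lesssim V(I)$ for $I \in \cI_j(Q)$ by \eqref{eq:Vplus}. Since $(q-1)p = q$, the $j$th term of the sum above is at most a constant times
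\[
\cT\,2^{-j}\|g\|\Big(\sum_{Q \in \cG}\sum_{I \in \cI_j(Q)}\lambda(I)(V_Q^+)^q\Big)^{1/p} \lesssim \cT\,2^{-j}\|g\|\,D^{q-1}.
\]
We have shown that $D^q \lesssim \cT_*^q\|g\|^q + \cT\|g\|D^{q-1}$. As $D$ is finite, the claim follows.
\end{proof}

\section{The case $T(\cB) \supsetneq Q$}
This is the part where the stopping data of $f$ meet condition (1). Let $Q \in \cG$ and $F = Q^a$.

If $p \ge 2$, or if $Q = F$, then no interval $I \subset Q$ belongs to a block whose top strictly contains $Q$. So $f_Q^{\mathrm{up}} = \av{f}_Q1_Q$. If $p<2$ and $Q \ne F$, the only block that can occur is $\cB_F$, and
\[
f_Q^{\mathrm{up}} = \av{f}_Q1_Q + \sum_{I \in \cB_F,\ I \subset Q}\Delta_I f = \big(\av{f}_Q - m_F(Q) + \Pi_{\cB_F}f\big)1_Q .
\]
Put $\varphi_F = \Pi_{\cB_F}f$ if $p<2$, and $\varphi_F = 0$ if $p \ge 2$. Recall that $E_Q \subset Q^{\mathrm{mid}}$. In all cases \eqref{eq:corona} and Lemmas \ref{lem:N} and \ref{lem:max} give
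\[
Nf_Q^{\mathrm{up}} \lesssim \av{f}_F\,\cH 1_F + \cH\varphi_F \qquad \text{on } E_Q .
\]
The right-hand side depends on $Q$ only through $F$.

For $p<2$, Lemma \ref{lem:bounded} lets us write each of the positive and negative parts of $\varphi_F$ as $(K+4)\av{f}_F\sum_{i \ge 1}2^{-i}1_{A_i}$ with Borel sets $A_i \subset F$. So for every $p$, condition (1) implies that
\[
\int_F\big(\av{f}_F\,\cH 1_F + \cH\varphi_F\big)^p\,d\omega \lesssim \cT^p\av{f}_F^p\,\sigma(F).
\]
The sets $E_Q$ with $Q^a = F$ are disjoint subsets of $F$. Lemma \ref{lem:data} now yields
\[
\sum_{Q \in \cG}\int_{E_Q}(Nf_Q^{\mathrm{up}})^p\,d\omega \lesssim \cT^p\sum_{F \in \cF}\av{f}_F^p\,\sigma(F) \lesssim \cT^p\|f\|_p^p .
\]
By H\"older's inequality, $\sum_Q g_Q\int_{E_Q}Nf_Q^{\mathrm{up}}\,d\omega \lesssim \cT\|f\|_p\|g\|$. This was the last of the three parts. Proposition \ref{prop:key} is proved, and with it the bound $\cN \lesssim \cT+\cT_*$.

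\section{Conditions on the linear operator}\label{sec:linear}
We use Kolmogorov's inequality in the form
\begin{equation}\label{eq:Kol}
\int_I|h|\,d\omega \lesssim \|h\|_{L^{p,\infty}(\omega)}\,\omega(I)^{1/q}.
\end{equation}
By \eqref{eq:Kol}, the next lemma gives $\cT_* \lesssim \cT+\cT_w$, and so it finishes the proof of Theorem \ref{thm:main}. It is a Cotlar inequality, proved by passing to a doubling scale as in \cite{NTVc}.

\begin{lem}
If \eqref{eq:Ap} holds and $\cT_w<\infty$, then
\[
\|\cH f\|_{L^{p,\infty}(\omega)} \lesssim (\cT+\cT_w)\|f\|_p
\]
for all compactly supported $f \in L^p(\sigma)$.
\end{lem}
\begin{proof}
We may assume that $\sigma \ne 0$. Let $x$ belong to the support of $\omega$, and write $B(r) = [x-r,x+r]$. Define
\[
G(x) = \sup_{r>0}\Big(\frac{1}{\omega(B(r))}\int_{B(r)}|f|^p\,d\sigma\Big)^{1/p}, \qquad \eta(r) = \frac{\sigma(B(r))^{1/q}\omega(B(r))^{1/p}}{r}.
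\]
Besicovitch's covering theorem gives $\|G\|_{L^{p,\infty}(\omega)} \lesssim \|f\|_p$. By H\"older's inequality and \eqref{eq:Ap},
\begin{equation}\label{eq:eta}
\frac1r\int_{B(r)}|f|\,d\sigma \le \eta(r)G(x), \qquad \eta(r) \le 2\cT .
\end{equation}
In particular, $Mf(x) \le 2\cT G(x)$.

Let $0<\delta<\eps$ and $r_i = 2^i\eps$. Let $n \ge 0$ be the least integer such that
\[
\omega(B(2r_n)) \le 2^{2p}\omega(B(r_n)).
\]
It exists because \eqref{eq:Ap} forces $\omega(B(r)) = O(r^p)$ as $r \to \infty$. For $0 \le i \le n$ we have $\omega(B(r_i)) \le 2^{-2p(n-i)}\omega(B(r_n))$, and hence $\eta(r_i) \le 2^{-(n-i)}\eta(r_n)$. Summing \eqref{eq:eta} over the annuli gives
\[
|H_\eps f(x)-H_{2r_n}f(x)| \lesssim \cT G(x).
\]

Put $B = B(r_n)$. For $x' \in B$, the smoothness of the kernel gives
\[
\big|H_{2r_n}f(x) - H_\delta f(x') + H_\delta(f1_{2B})(x')\big| \lesssim Mf(x).
\]
We average this over $x' \in B$ with respect to $\omega$. By \eqref{eq:Kol} and the choice of $n$,
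\[
\frac{1}{\omega(B)}\int_B|H_\delta(f1_{2B})|\,d\omega \lesssim \cT_w\frac{\|f1_{2B}\|_p}{\omega(B)^{1/p}} \lesssim \cT_wG(x).
\]
Altogether,
\[
\sup_{\eps>\delta}|H_\eps f(x)| \lesssim M_\omega(H_\delta f)(x) + (\cT+\cT_w)G(x),
\]
where $M_\omega$ is the centred maximal operator with respect to $\omega$. This operator is bounded on $L^s(\omega)$ for all $s>1$, and so on $L^{p,\infty}(\omega)$ by interpolation. Take weak type norms and let $\delta \to 0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L2}]
We use the two weight theorem for the linear Hilbert transform \cite{LSSU,L}. It states the following for measures $\sigma$ and $\omega$ without common point masses. The operators $H_\eps - H_\delta$, $0<\eps<\delta$, are uniformly bounded from $L^2(\sigma)$ to $L^2(\omega)$ if and only if $\sup_I P(\sigma,I)P(\omega,I)<\infty$ and, uniformly in $I$, $\eps$ and $\delta$,
\[
\int_I|(H_\eps-H_\delta)1_I|^2\,d\omega \lesssim \sigma(I), \qquad \int_I|(H^\omega_\eps-H^\omega_\delta)1_I|^2\,d\sigma \lesssim \omega(I).
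\]
Letting $\delta \to \infty$ and using Fatou's lemma, we see that $H_\eps-H_\delta$ may be replaced by $H_\eps$ throughout.

Either side of the equivalence in the corollary implies condition (1) of Theorem \ref{thm:main}. It therefore implies \eqref{eq:Ap}, which excludes common point masses. If \eqref{eq:main} holds, then the operators $H_\eps$ are uniformly bounded, and the three conditions follow. Conversely, the three conditions imply that the operators $H_\eps$ are uniformly bounded. Then $\cT_w<\infty$, and Theorem \ref{thm:main} gives \eqref{eq:main}.
\end{proof}

\end{document}
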